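\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Lm}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\ev}{{\rm ev}}
\newcommand{\odd}{{\rm odd}}
\newcommand{\id}{{\rm id}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Katok or infinity: local rigidity of Finsler compact space forms with finitely many closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

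\begin{abstract}
{\it Let $F_a$ be a Katok metric with rationally independent frequencies on a sphere or lens space $S^{2n+1}/\Gamma$. It has exactly $2n+2$ closed geodesics. Let $F$ be a nearby smooth Finsler metric for which these $2n+2$ geodesics keep their lengths. We prove that if the frequencies are Diophantine, then either $F$ has infinitely many closed geodesics, or its geodesic flow is smoothly conjugate to that of $F_a$. The metric $F$ is not assumed to be bumpy. The alternative fails for every non-Diophantine choice of the frequencies. We also prove that every Diophantine quasi-periodic Reeb flow on a closed manifold of any dimension is locally determined by its unmarked period spectrum. The proofs combine Morse theory and Smith theory on the free loop space with a KAM iteration.}
\end{abstract}

\section{Introduction}

Let $M=S^{2n+1}/\Gamma$, $n\ge1$, where $\Gamma$ is a finite group of diagonal unitary matrices acting freely on $S^{2n+1}\subset\C^{n+1}$. Thus $M$ is the sphere or a lens space. Katok \cite{Ka} found Finsler metrics on $M$ with only $2n+2$ closed geodesics, and Liu \cite{Liu} proved that no bumpy metric with suitably pinched flag curvature has fewer. This paper asks how much of Katok's example is forced by the finiteness of the number of closed geodesics. Near almost every Katok metric, once the lengths are fixed, the answer is the whole geodesic flow.

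All metrics and contact forms below are of class $C^\infty$. The $m$-th iterate of a closed geodesic $c:\R/\Z\to M$ is $c^m(t)=c(mt)$, and $c$ is {\it prime} if it is not a proper iterate. When we count closed geodesics we count prime ones, up to translation of the parameter. A metric is {\it bumpy} if $1$ is not an eigenvalue of the linearized Poincar\'e map $P_c$ of any closed geodesic $c$. The geodesic flow of $F$ is the Hamiltonian flow of the dual norm $F^*$ on $T^*M\setminus0$. We call $F$ and $F'$ {\it conjugate} if $F^*\circ\Psi=F'^*$ for a $C^\infty$ symplectomorphism $\Psi$ of $T^*M\setminus0$ which commutes with multiplication by positive numbers. Such a $\Psi$ intertwines the geodesic flows and preserves time.

For $a=(a_0,\dots,a_n)\in(0,1)^{n+1}$, Katok's metric $F_a$ is defined by
\begin{equation}\label{katok}
F_a^*=|p|+a_0J_0+\dots+a_nJ_n ,
\end{equation}
where $|p|$ is the round norm and $J_j$ is the angular momentum in the $j$-th complex line. If $1,a_0,\dots,a_n$ are rationally independent, its closed geodesics on the sphere are the $n+1$ coordinate circles, each with both orientations (cf. \cite{Zi2}). Their lengths are
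\begin{equation}\label{lengths}
\ell_j^\pm=\frac{2\pi}{1\pm a_j},\qquad 0\le j\le n .
\end{equation}

These examples led to the conjecture, which goes back to Anosov \cite{An}, that no Finsler sphere has fewer closed geodesics than Katok's. Bangert and Long \cite{BL} proved it on $S^2$. For bumpy metrics under index or curvature conditions it was proved by Duan, Long and Wang \cite{DLW}, and on space forms by Liu \cite{Liu}. Recent lower bounds under weaker conditions are due to Liu and Qi \cite{LQ} and to Dong and Duan \cite{DD}. In the Riemannian case, the preprints \cite{Op} and \cite{CDZ} obtain infinitely many closed geodesics on every sphere.

One also expects a metric with finitely many closed geodesics to resemble Katok's (cf. Long \cite{Lo2}). On $S^2$ their number is two, by Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CHHL}. For non-degenerate dynamically convex Reeb flows on spheres, \c Cineli, Ginzburg and G\"urel obtained the exact number of orbits in the centrally symmetric case \cite{CGG1} and on $S^5$ \cite{CGG2}. The homological methods used in higher dimensions do not detect orbits with trivial local homology, and they do not determine the flow. In fact, Katok also constructed metrics with finitely many closed geodesics and ergodic geodesic flow. Our main result shows that, locally, arithmetic decides between rigidity and flexibility.

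A vector $\om\in\R^d$ is {\it Diophantine} if there are $\gamma,\tau>0$ with $|l\cdot\om|\ge\gamma|l|^{-\tau}$ for all $l\in\Z^d\setminus0$. Almost every vector is Diophantine.

\begin{theorem}\label{main}
Let $1,a_0,\dots,a_n$ be rationally independent. Denote by $\mathcal F_a$ the set of Finsler metrics on $M=S^{2n+1}/\Gamma$ which have a contractible closed geodesic, not necessarily prime, of each of the $2n+2$ lengths (\ref{lengths}).

(i) If $(1,a)$ is Diophantine, there are $r\in\N$ and a $C^r$-neighborhood $\mathcal V$ of $F_a$ such that every $F\in\mathcal V\cap\mathcal F_a$ either has infinitely many closed geodesics or is conjugate to $F_a$.

(ii) If $(1,a)$ is not Diophantine, every $C^\infty$-neighborhood of $F_a$ contains a bumpy metric in $\mathcal F_a$ which has exactly $2n+2$ closed geodesics and is not conjugate to $F_a$.
\end{theorem}

The closed geodesics of $F_a$ persist under perturbation. Near $F_a$, membership in $\mathcal F_a$ therefore amounts to $2n+2$ equations, which fix the frequencies. Nothing is assumed about the Poincar\'e maps or about any other closed geodesic.

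\begin{corollary}
In case (i), a metric $F\in\mathcal V\cap\mathcal F_a$, bumpy or not, has either exactly $2n+2$ or infinitely many closed geodesics. In the first case they are all irrationally elliptic, the geodesic flow lies in a smooth torus action, and $F$ has the same Holmes--Thompson volume as $F_a$.
\end{corollary}

If all the periods are prescribed, no topological assumption is needed. By a {\it period} we mean the period of a closed orbit, prime or not.

\begin{theorem}\label{reeb}
Let $\alpha$ be a contact form on a closed connected manifold $Y$, invariant under an action of $\T=\R^d/2\pi\Z^d$. Suppose that its Reeb field is the generator of a Diophantine vector $\om\in\R^d$. Then there are $r\in\N$ and a $C^r$-neighborhood of $\alpha$ with the following property. If a contact form $\beta$ in this neighborhood has the same kernel as $\alpha$, and every period of $\beta$ is a period of $\alpha$, then $\Psi^*\beta=\alpha$ for a $C^\infty$ diffeomorphism $\Psi$ of $Y$.
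\end{theorem}

\begin{remark}
Theorem \ref{reeb} applies to Diophantine ellipsoids in $\R^{2n}$ and to Diophantine Katok metrics on all compact rank one symmetric spaces. Both theorems are local. They do not settle Anosov's conjecture for arbitrary metrics.
\end{remark}

The closest earlier result known to us is Herman's local rigidity theorem for Diophantine pseudo-rotations of the two-dimensional disc, published by Fayad and Krikorian \cite{FK}. As there, we use a KAM iteration, and the obstruction at each step is the mean value $\av f$ of the perturbation $f$ over the torus. The new point is the estimate
$$\|\av f\|_{C^0}\le C\|f\|_{C^3}^{1+\kappa},\qquad \kappa>0,$$
valid in all dimensions. To prove it we approximate the unperturbed flow by a periodic flow, as in Lochak \cite{Loc}, with a period almost as large as $\|f\|_{C^3}^{-1}$. If the estimate failed, a closed orbit with a new period would bifurcate from the periodic flow, in the manner of Weinstein \cite{We}. A related spectral estimate for pseudo-rotations is due to Ginzburg and G\"urel \cite{GG}. For Theorem \ref{main} we must also show that the new orbit forces infinitely many. For this we adapt to the loop space the combination of Smith theory and index recurrence in \cite{CGG1}, which builds on Shelukhin \cite{Sh}. Doubling of loops is also central in \cite{Op} and \cite{CDZ}.

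Section 2 collects the critical point theory we need, and Section 3 describes Katok's metrics and their perturbations. In Section 4 we show that near $F_a$, finiteness forces all critical modules into even degrees. Section 5 constructs the periodic approximations and Section 6 proves the mean value estimate. Theorems \ref{main} and \ref{reeb} are proved in Section 7.

We write $\lfloor x\rfloor$ and $\lceil x\rceil$ for the floor and the ceiling of $x$. The labels $\ev$ and $\odd$ denote the parts of even and odd degree, and equivariant (co)homology is that of the Borel construction. A subset of $(0,\infty)$ is {\it relatively dense} if it meets every interval of some fixed length.

\section{Critical point theory for closed geodesics}

Let $F$ be a Finsler metric on $S^{2n+1}$ and let $\Lm$ be the space of $H^1$ loops, with its natural $S^1$-action. Set
$$E(\gamma)=\frac12\int_0^1F(\gamma,\dot\gamma)^2\,ds,\qquad \Lm^t=\{\gamma\in\Lm\mid E(\gamma)\le t^2/2\}.$$
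Thus $\Lm^0$ consists of the constant loops. We call $t>0$ {\it regular} if it is not the length of a closed geodesic. For regular $t$, the space $\Lm^t$ deformation retracts onto a compact finite dimensional manifold of broken geodesics. The retraction does not increase $E$, and with an even number of equal time steps it commutes with $\Z_2\subset S^1$.

Denote by $i(c)$, $\nu(c)=\dim\ker(P_c-I)$ and $\hat i(c)$ the index, the nullity and the mean index of $c$. We use the following facts (cf. \cite{Ra}, \cite{BL}). The local homology of an isolated critical circle $S^1\cdot c$ lies in the degrees
\begin{equation}\label{support}
i(c)\le j\le i(c)+\nu(c)+1 .
\end{equation}
Its $S^1$-equivariant local homology over $\Q$ is the {\it critical module} $\overline C_*(E,c)$, which is finite dimensional. If $c$ is prime, $\nu(c^m)=0$ and $i(c^m)-i(c)$ is even, then $\overline C_*(E,c^m)$ is one copy of $\Q$ in degree $i(c^m)$.

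By \cite{LL} and \cite[Theorems 8.3.1 and 10.1.2]{Lo1},
\begin{equation}\label{meanineq}
m\hat i(c)-2n\le i(c^m)\le i(c^m)+\nu(c^m)\le m\hat i(c)+2n ,
\end{equation}
\begin{equation}\label{iter}
i(c^m)=e_0m+e_1+e_2\frac{1+(-1)^m}2+2\sum_j\lceil m\theta_j\rceil+2\sum_j\big(\lceil m\theta_j'\rceil-\lfloor m\theta_j'\rfloor\big).
\end{equation}
Here $e_0,e_1,e_2$ are integers depending on $c$, and the numbers $e^{2\pi\sqrt{-1}\theta_j}$, $e^{2\pi\sqrt{-1}\theta'_j}$ are certain eigenvalues of $P_c$. In particular $\hat i(c)=e_0+2\sum\theta_j$, and $i(c^{m+2})-i(c^m)$ is always even.

The next lemma is an elementary form of the common index jump theorem (cf. \cite{DLW}).

\begin{lemma}\label{recur}
Let $c_1,\dots,c_q$ be closed geodesics of lengths $L_1,\dots,L_q$, and let $\bar m\in\N$ and $\delta>0$. For all $T$ in a relatively dense set there are integers $m_k>\bar m$ and $N_k$ such that, for $1\le k\le q$ and $1\le m\le\bar m$,
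$$|m_kL_k-T|<\delta,\qquad |m_k\hat i(c_k)-2N_k|<\delta,$$
$$i(c_k^{m_k+m})=2N_k+i(c_k^m),\qquad \nu(c_k^{m_k+m})=\nu(c_k^m).$$
\end{lemma}

\begin{proof}
Let $Q$ be an even common multiple of the orders of all roots of unity among the eigenvalues of the maps $P_{c_k}$. Consider the numbers $T/(QL_k)$ and $T\theta/L_k$, where $e^{2\pi\sqrt{-1}\theta}$ runs through the unit eigenvalues of $P_{c_k}$. A linear flow on a torus is uniformly recurrent, so for a relatively dense set of large $T$ all these numbers are as close to integers as we wish. Let $m_k$ be the multiple of $Q$ nearest to $T/L_k$. Then $m_k\theta$ is an integer for rational $\theta$ and is close to an integer for irrational $\theta$. The assertions follow from (\ref{iter}), with $2N_k$ the integer nearest to $m_k\hat i(c_k)$.
\end{proof}

\begin{lemma}\label{life}
For every Finsler metric on $S^{2n+1}$ there is $C_0>0$ such that, for all regular $t$, a class in $H_*(\Lm^t;\Z_2)$ which vanishes in $\Lm$ already vanishes in $\Lm^{t+C_0}$.
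\end{lemma}

For Riemannian metrics a statement of this kind is proved by cutting loops in \cite{CDZ}, following \cite{Op}. We use instead multiplication by an invertible class, as in \cite{KS}.

\begin{proof}
All coefficients are in $\Z_2$. For $t\in\R\cup\{\infty\}$ let $R^t_*$ be the Rabinowitz Floer homology of the boundary of $\{F^*\le1\}\subset T^*S^{2n+1}$ in the action window $(-\infty,t)$. We quote four results.

(a) There are associative products $R^s\otimes R^t\to R^{s+t}$ of degree $-(2n+1)$ which commute with the continuation maps. The unit lies in $R^t$ for every $t>0$, and $R^\infty=\varinjlim R^t$ \cite[Section 10]{CO}.

(b) For $0<t\le\infty$ there are exact sequences, natural in $t$,
$$0\to H_*(\Lm^t)\to R^t_*\to H^{1-*}(\Lm)\to0 .$$
For $0<t<\infty$ one has $R^{-t}_*\cong H^{1-*}(\Lm,\Lm^t)$, and the induced map to $H^{1-*}(\Lm)$ is the natural one. This is the exact sequence and the duality of \cite{CFO} and \cite{CO}, combined with the filtered Viterbo isomorphism for Finsler metrics \cite{GX}. The long exact sequence breaks up because $\chi(S^{2n+1})=0$.

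(c) The ring $R^\infty$, which does not depend on $F$, contains an invertible class $U$ of degree $4n+1$. See the computation for odd dimensional spheres in \cite{CHO}.

(d) For a non-zero homogeneous class $X\in H_*(\Lm)$ let ${\rm cr}(X)$ be the infimum of the $t$ such that $X$ comes from $\Lm^t$. There is $\bar\alpha>0$ such that $\deg X-\bar\alpha\,{\rm cr}(X)$ is bounded. This is the resonance theorem of Hingston and Rademacher \cite{HR}, valid for Finsler metrics on spheres of dimension at least three.

Put $\sigma=2n/\bar\alpha$. For $k\ge2$, the class $U^k$ is a homology class of $\Lm$ of degree $2n+1+2nk$, and $U^{-k}$ corresponds by (b) to a cohomology class of degree $2n(k-1)$. By (d) there is $C$, independent of $k$, such that the first comes from $\Lm^{k\sigma+C}$ and the second vanishes on $\Lm^{k\sigma-C}$. Hence for large $k$ there are lifts $u_{\pm k}\in R^{\pm k\sigma+C}$ of $U^{\pm k}$.

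By (b), for $t>0$ the kernel of $R^t\to R^\infty$ equals the kernel of $H_*(\Lm^t)\to H_*(\Lm)$, and it is finite dimensional for regular $t$. So there is $C'$ such that every class of level at most $2C+\sigma$ which vanishes in $R^\infty$ vanishes in $R^{C'}$.

Now let $\xi\in R^t$ vanish in $R^\infty$, with $t$ large, and choose $k$ with $k\sigma\le t<(k+1)\sigma$. Both $u_ku_{-k}-1$ and $u_{-k}\xi$ vanish in $R^{C'}$. Therefore $\xi=u_k(u_{-k}\xi)=0$ in $R^{t+C+C'}$. Bounded values of $t$ are covered by finite dimensionality.
\end{proof}

\section{Katok's metrics on spheres and compact space forms}

From now on $1,a_0,\dots,a_n$ are rationally independent. The functions $|p|,J_0,\dots,J_n$ generate commuting $2\pi$-periodic flows on $T^*S^{2n+1}\setminus0$, and these commute with $\Gamma$. So a torus of dimension $n+2$ acts on $T^*M\setminus0$, and the geodesic flow of $F_a$ is its one-parameter subgroup with frequency vector $\om=(1,a)$. The rest of this section takes place on the sphere.

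Let $c$ be the closed geodesic of $F_a$ of length $2\pi/w$, where $w=1\pm a_j$. The eigenvalues of $P_c$ are not roots of unity, and (cf. \cite{Zi2})
\begin{equation}\label{katokindex}
i(c^m)=2n+2\sum_{k\ne j}\left(\left\lfloor\frac{m(1+a_k)}w\right\rfloor+\left\lfloor\frac{m(1-a_k)}w\right\rfloor\right).
\end{equation}
Indeed, the $h$-th Fourier mode of a variation in the $k$-th complex line is negative exactly when $|hw/m-a_k|<1$. All these indices are even. The value $2n$ occurs only for $m=1$ and $w=1+\max_ja_j$, that is, for the shortest closed geodesic.

As in \cite{Liu}, we use $F_a$ to obtain topological information.

\begin{lemma}\label{extend}
With coefficients in $\Z_2$ or in $\Q$, the map $H^{\ev}_{S^1}(\Lm)\to H^{\ev}(\Lm)$ is onto.
\end{lemma}

\begin{proof}
By (\ref{katokindex}) the negative bundles of $F_a$ are orientable and of even rank. The critical circle of $c^m$ thus contributes $H^{*-i(c^m)}(B\Z_m;\Z)$ to $H^*_{S^1}(\Lm,\Lm^0;\Z)$, and this lies in even degrees. So $H^{\odd}_{S^1}(\Lm,\Lm^0;\Z)=0$. By the Gysin sequence, every class in $H^{\ev}(\Lm,\Lm^0;\Z)$ has an equivariant extension. Every class of positive even degree in $H^*(\Lm;\Z)$ vanishes on $\Lm^0$, so it has an equivariant extension too. Finally $H^*(\Lm;\Z)$ is torsion free \cite{Zi1}, so we may change the coefficients.
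\end{proof}

\begin{lemma}\label{nearby}
Suppose $F^*$ is sufficiently $C^2$-close to $F_a^*$.

(i) $F$ has a unique shortest closed geodesic. It is non-degenerate and has index $2n$. Every other closed geodesic, prime or not, has index at least $2n+2$.

(ii) A closed geodesic of $F$ of length $\ell_j^\pm$ is prime, and all its iterates have even index. Its Poincar\'e map tends to that of the corresponding geodesic of $F_a$ as $F^*\to F_a^*$.
\end{lemma}

\begin{proof}
Geodesics of $F_a$ have conjugate points at distance $\pi$. Hence, for $F$ near $F_a$, every geodesic segment of length $2\pi$ has positive index. A closed geodesic of length $L$ then has index at least $\lfloor L/2\pi\rfloor$. Fix a value $L$, regular for $F_a$, larger than $2\pi(2n+2)$ and than all $2\ell_j^\pm$. Since $F_a$ is bumpy, the closed geodesics of $F$ of length at most $L$ are the continuations of those of $F_a$ and have the same indices. The numbers $m\ell_j^\pm$ are pairwise distinct. Both assertions now follow from (\ref{katokindex}) and the evenness of $i(c^{m+2})-i(c^m)$.
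\end{proof}

\section{Parity of the critical modules}

\begin{theorem}\label{parity}
Let $F$ be a Finsler metric on $S^{2n+1}$ which has finitely many closed geodesics and satisfies the conclusion of Lemma \ref{nearby}(i). Then $H^{\odd}_{S^1}(\Lm^t,\Lm^s;\Q)=0$ for all regular $s<t$. Consequently
\begin{equation}\label{additive}
\dim H^{S^1}_*(\Lm^t,\Lm^s;\Q)=\sum_c\dim\overline C_*(E,c),
\end{equation}
where the sum is over the critical circles with length in $(s,t)$.
\end{theorem}

\begin{proof}
In Steps 1 and 2 the coefficients are in $\Z_2$. For regular $t$ put
$$D(t)=\dim\ker\big(H_{\ev}(\Lm^t)\to H_{\ev}(\Lm)\big)=\dim{\rm coker}\big(H^{\ev}(\Lm)\to H^{\ev}(\Lm^t)\big).$$
Let $u$ be the generator of $H^2(BS^1)$.

\medskip
{\bf Step 1.} {\it If $2t$ is regular, then $D(t)\le D(2t)$.}

Let $X=\Lm^{2t}$ and let $G$ be the cokernel of $H^{\ev}_{S^1}(\Lm)\to H^{\ev}_{S^1}(X)$. Suppose that a class in $H^{\ev}_{S^1}(X)$ comes from $\Lm$ after forgetting the action. By Lemma \ref{extend} and the Gysin sequence, it differs from the restriction of an equivariant class of $\Lm$ by a multiple of $u$. Thus $G/uG$ embeds in the cokernel defining $D(2t)$. So the $\Z_2[u]$-module $G$ has at most $D(2t)$ homogeneous generators, and
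\begin{equation}\label{G}
\dim G^j\le D(2t)\qquad\text{for every }j.
\end{equation}

Let $\Lm'\subset\Lm$ and $X'\subset X$ be the fixed sets of $\Z_2\subset S^1$. The map $\gamma\mapsto\gamma^2$ identifies $(\Lm,\Lm^t)$ with $(\Lm',X')$. Let $\theta$ generate $H^1(B\Z_2)$. For every $S^1$-pair, the Leray--Hirsch theorem gives $H^*_{\Z_2}=H^*_{S^1}\oplus\theta H^*_{S^1}$, with $u=\theta^2$. The finite dimensional model of $X$ shows that $H^j_{\Z_2}(X,X')=0$ for large $j$. Hence $H^j_{S^1}(X)\cong H^j_{S^1}(X')$ for large $j$.

For $Z=\Lm'$ or $X'$ we have $H^*_{\Z_2}(Z)=H^*(Z)[\theta]$. For even $j$ let $\pi:H^j_{S^1}(Z)\to H^{\ev}(Z)$ be the sum of the coefficients of the even powers of $\theta$. This map commutes with restriction from $\Lm'$ to $X'$. Given $y\in H^{2i}(X')$, write $y=y_0+\theta y_1$ with $y_0,y_1\in H^*_{S^1}(X')$. Then $\pi(u^{j/2-i}y_0)$ equals $y$ plus terms of lower degree. So $\pi$ is onto for $Z=X'$ and large $j$. It follows that $G^j$ maps onto the cokernel of $H^{\ev}(\Lm')\to H^{\ev}(X')$, whose dimension is $D(t)$. Now use (\ref{G}).

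\medskip
{\bf Step 2.} {\it $D(t)=0$ for every regular $t$.}

If $D>0$ on an interval $I$ of regular values, then by Step 1 we have $D>0$ at all regular values in $2^kI$, for every $k$. It therefore suffices to show that $D$ vanishes on a relatively dense set of regular values.

Let $c_1,\dots,c_q$ be the prime closed geodesics, with lengths $L_k$, and let $c_1$ be the shortest. Fix $\eta>0$ such that every closed geodesic other than $c_1$ is longer than $L_1+2\eta$. With $C_0$ from Lemma \ref{life}, fix $\bar m>(C_0+L_1+2\eta)/L_1$. Take a small $\delta<\eta$ and a large $T$ as in Lemma \ref{recur}. Then $t=T+L_1+\eta$ is regular.

Suppose $D(t)>0$. Then for some even $j$ the persistence module $s\mapsto H_j(\Lm^s)$ has a finite bar containing $t$. By Lemma \ref{life} this bar has length at most $C_0$. It begins at a geodesic $c_k^{m_k+m}$ with non-zero local homology in degree $j$, and it ends at a geodesic $c_l^{m_l+m'}$ with non-zero local homology in degree $j+1$. Here $|m|,|m'|\le\bar m$.

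By (\ref{support}) and (\ref{meanineq}), $|N_k-N_l|$ is bounded independently of $T$. Since $T$ is large, $\hat i(c_k)/L_k=\hat i(c_l)/L_l$. Since $\delta$ is small, $N_k=N_l=:N$.

The first geodesic is shorter than $t$, so either $m\le0$ or $(k,m)=(1,1)$. In both cases its index plus nullity is at most $2N+2n$, by (\ref{meanineq}) and by Lemma \ref{recur} respectively. As $j$ is even, (\ref{support}) gives $j\le2N+2n$. The second geodesic is longer than $t$, so $m'\ge1$ and $(l,m')\ne(1,1)$. Hence
$$j+1\ge2N+i(c_l^{m'})\ge2N+2n+2,$$
a contradiction.

\medskip
{\bf Step 3.} {\it Passage to rational coefficients.}

For even $j$, the kernel of $H_j(\Lm^t;\Z)\to H_j(\Lm;\Z)$ is a direct summand, because the target is free. By Step 2 its reduction modulo $2$ is zero, so it is finite. Thus, with rational coefficients from now on, $H^{\ev}(\Lm)\to H^{\ev}(\Lm^t)$ is onto.

As in Step 1, it follows that $H^{\ev}_{S^1}(\Lm)\to H^{\ev}_{S^1}(\Lm^t)$ is onto. The same holds for $s$, so $H^{\odd}_{S^1}(\Lm^t,\Lm^s)$ embeds in $H^{\odd}_{S^1}(\Lm^t)$. Also $H^{\ev}_{S^1}(\Lm^t)\to H^{\ev}(\Lm^t)$ is onto, so by the Gysin sequence $u$ acts injectively on $H^{\odd}_{S^1}(\Lm^t)$. But $u$ acts nilpotently on the finite dimensional space $H^{\odd}_{S^1}(\Lm^t,\Lm^s)$. This space is therefore zero.

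Applied to single levels, this shows that all critical modules lie in even degrees. All connecting homomorphisms then vanish, which gives (\ref{additive}).
\end{proof}

\section{Periodic approximations of a Diophantine flow}

Let $(Y,\alpha)$, $\T$ and $\om$ be as in Theorem \ref{reeb}. The main example is $Y=\{F_a^*=1\}$ with $\om=(1,a)$.

By a {\it Hamiltonian} we mean a smooth function $K$ on the symplectization $(0,\infty)\times Y$ which is homogeneous of degree one. We identify $K$ with its restriction to $Y$. Its flow $\phi_K^t$ is homogeneous and descends to $Y$, where it is generated by the contact vector field $X_K$ with $\alpha(X_K)=K$. For $K>0$ this is the Reeb flow of $\alpha/K$. For $v\in\R^d$ let $H_v$ be the Hamiltonian of the corresponding subgroup $\phi_v^t$ of $\T$. It is linear in $v$, and $H_\om=1$ on $Y$.

Let $\|\cdot\|_m$ be the $C^m$-norm on $Y$ defined by a $\T$-invariant Riemannian metric, and let $\av f$ be the average of $f$ over $\T$. From now on, constants denoted by $C$ or $C_m$ depend only on these data and on the orders of the norms involved.

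We record two standard tools. First, expanding $h$ in a Fourier series with respect to $\T$, we find $\sigma\in\N$ such that for every smooth $h$ with $\av h=0$ the equation
\begin{equation}\label{cohom}
\frac d{dt}\Big|_{t=0}\chi\circ\phi_\om^t=h\quad\text{has a solution with}\quad\|\chi\|_m\le C_m\|h\|_{m+\sigma}\ \text{ for all }m.
\end{equation}
Second, if $\|\chi\|_2\le1$, $|s|\le2$ and $m\ge1$, the usual tame estimates (cf. \cite{Ha}) give, for every Hamiltonian $K$,
\begin{equation}\label{tame}
\|\phi_\chi^s-\id\|_m\le C_m\|\chi\|_{m+1},\qquad \|K\circ\phi^s_\chi\|_m\le C_m\big(\|K\|_m+\|K\|_1\|\chi\|_{m+1}\big).
\end{equation}
Also $\|K\circ\phi_\chi^s-K\|_0\le C\|K\|_1\|\chi\|_1$. Compositions of Hamiltonians with flows are taken on the symplectization.

\begin{lemma}\label{approx}
There is $\kappa\in(0,\frac12)$ with the following property. Fix an integer $B\ge0$, let $\ep>0$ be sufficiently small, and let $\lambda_i:\Z^d\to\Z/q_i\Z$ be at most $B$ surjective homomorphisms with $q_i>B!$. Then there are $T>0$ and $v\in\R^d$ such that $p=Tv/2\pi$ lies in $\Z^d$, $\lambda_i(p)\ne0$ for all $i$, and
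\begin{equation}\label{Tv}
\ep^{\kappa-1}\le T\le3\ep^{\kappa-1},\qquad |v-\om|\le C\ep^{1+\kappa}.
\end{equation}
The constant $C$ and the threshold for $\ep$ depend only on $\om$ and $B$.
\end{lemma}

\begin{proof}
Every ball of small radius $\eta$ in $\T$ supports a function $\varphi$ of mean $1$ with $\|\varphi\|_\sigma\le C\eta^{-\nu}$, where $\nu=d+\sigma$. Solve (\ref{cohom}) on $\T$ with $h=\varphi-1$. Outside the ball the solution decreases at unit speed along the flow. Hence every orbit segment of duration $L=C\eta^{-\nu}$ meets the ball.

Put $\kappa=1/(2\nu+2)$ and $\eta=\ep^{2\kappa}$, so that $L=C\ep^{2\kappa-1}$. The translates by $2\pi\Z^d$ of the open set
$$O=\{t\om+x\mid |t|<L,\ |x|<\eta\}$$
cover $\R^d$. As $\R^d$ is connected, the vectors $p\in\Z^d$ with $2\pi p\in O-O=2O$ generate $\Z^d$. The elements of order at most $B$ in $\Z/q_i\Z$ lie in a proper subgroup. So for each $i$ there is such a vector $p_i$ for which $\lambda_i(p_i)$ has order greater than $B$.

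Choose $p_0\in\Z^d$ with $2\pi p_0\in2\ep^{\kappa-1}\om+O$, and consider $p=p_0+\sum n_ip_i$ with integers $0\le n_i\le B$. Each $\lambda_i(p)$ vanishes for at most a fraction $1/(B+1)$ of the choices. So some choice has $\lambda_i(p)\ne0$ for all $i$. For this choice $2\pi p=T\om+x$, with $|T-2\ep^{\kappa-1}|\le(1+2B^2)L$ and $|x|\le(1+2B^2)\eta$. This gives (\ref{Tv}).
\end{proof}

It is essential that the constants in the next lemma do not depend on $T$.

\begin{lemma}\label{window}
There is $C_1$ such that, for every sufficiently small $c_1>0$, there is $c_0>0$ with the following property. Let $|v-\om|\le c_0$, $T\ge1$ and $Tv\in2\pi\Z^d$. Let $K$ be a Hamiltonian with $\delta:=T\|K-H_v\|_2\le c_0$, and let $|t-T|\le c_1$.

(i) On $Y$ we have $\|\phi_K^t-\id\|_1\le C_1(\delta+|t-T|)$.

(ii) If $t$ is a period of $K$, then $|t-T|\le C_1\delta<c_1/2$.

(iii) Suppose $K=(1+b)H_v$ for a $\phi_v$-invariant function $b$ on $Y$. If $t$ is a period of $K$, then $t=T/(1+b_0)$ for a critical value $b_0$ of $b$.
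\end{lemma}

\begin{proof}
The isotopy $\phi_v^{-t}\phi_K^t$ is generated by $(K-H_v)\circ\phi_v^t$. This Hamiltonian has $C^2$-norm $\delta/T$, because $\T$ acts by isometries. So for $0\le t\le2T$ the isotopy stays within $C\delta$ of the identity in $C^1$. Since $\phi_v^t=\phi_v^{t-T}$, we get (i). The generator of $\phi_v$ is close to the Reeb field, so $\phi_v^{t-T}$ moves every point by at least $|t-T|/C$. This gives (ii).

In (iii) the flows of $H_v$ and $bH_v$ commute. So $\phi_K^t$ is the time-one map of $K'=(t-T+tb)H_v$, whose vector field on $Y$ is $C^1$-small. A $C^1$-small vector field has no non-constant orbit of period one. A fixed point of $\phi_K^t$ in the symplectization therefore lies on a ray which is invariant under the flow of $K'$. The flow acts on this ray by dilations, and the dilation at time one is trivial. Hence $dK'=0$ there, and $K'=0$ by homogeneity. This means that $t(1+b)=T$ and $db=0$.
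\end{proof}

\section{The mean value estimate}

We consider two classes of positive Hamiltonians.

\medskip\noindent
{\bf (A)} In the setting of Theorem \ref{reeb}: those whose periods are all periods of $H_\om$.

\medskip\noindent
{\bf (B)} In the setting of Theorem \ref{main}(i): those which have finitely many prime closed orbits on $Y$, and a contractible closed orbit of each period $\ell_j^\pm$.

\medskip\noindent
Both classes are invariant under composition with homogeneous symplectomorphisms.

\begin{proposition}\label{key}
There are $\ep_0,C>0$ such that if $H=H_\om+f$ is of class (A) or (B) and $\|f\|_3\le\ep_0$, then
\begin{equation}\label{mean}
\|\av f\|_0\le C\|f\|_3^{1+\kappa}.
\end{equation}
\end{proposition}

Let $\ep=\|f\|_3>0$ be small, and take $T$ and $v$ from Lemma \ref{approx}. Put
$$g=H-H_v=f+H_{\om-v},\qquad \bar g=\frac1T\int_0^Tg\circ\phi_v^t\,dt .$$
Then $\|g\|_3\le C\ep$ and $T\ep\le3\ep^\kappa$, so Lemma \ref{window} applies to $H$ and to $H_\om$. We have $\av f=\av{\bar g}-H_{\om-v}$. By (\ref{Tv}) it suffices to prove
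\begin{equation}\label{goal}
\|\bar g\|_0\le C\big(|v-\om|+T\ep^2\big).
\end{equation}
Lemma \ref{window}(ii) for $K=H_\om$ shows that
\begin{equation}\label{close}
|t-T|\le CT|v-\om|\qquad\text{for every period $t$ of $H_\om$ with }|t-T|\le c_1 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{key} for class (A)]
Take $B=0$ in Lemma \ref{approx}. We use a generating function of the kind familiar from the study of translated points \cite{Sa}. Let $\beta=\alpha/H$. For $|t-T|\le c_1$ write $\phi_H^t(y)=\exp_yZ_t(y)$, and let $S_t(y)$ be the integral of $\beta$ over the short Riemannian geodesic $\gamma:[0,1]\to Y$ from $y$ to $\phi_H^t(y)$. The flow preserves $\beta$, so the boundary terms in the first variation cancel:
$$dS_t(\xi)=\int_0^1d\beta(J,\dot\gamma)\,ds .$$
Here $J$ is the Jacobi field along $\gamma$ with end values $\xi$ and $d\phi_H^t(\xi)$. Therefore, pointwise,
$$S_t=\beta(Z_t)+O(|Z_t|^2),\qquad dS_t=d\beta(\cdot,Z_t)+O(\|Z_t\|_1|Z_t|),\qquad \partial_tS_t=1+O(|Z_t|).$$
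By Lemma \ref{window}(i), $\|Z_t\|_1$ is small when $c_1$ and $\ep$ are. Since $\beta$ is a contact form close to $\alpha$, the equations $S_t(y)=0$ and $dS_t(y)=0$ imply $Z_t(y)=0$. Moreover $\frac12\le\partial_tS_t\le2$ and $\|S_T\|_0\le CT\ep$.

Hence there are $t_\pm$ within $c_1$ of $T$ with $\min S_{t_+}=0=\max S_{t_-}$. Both are periods of $H$, and so of $H_\om$. By (\ref{close}),
$$\|S_T\|_0\le2\max|t_\pm-T|\le CT|v-\om| .$$
On the other hand $\phi_H^T=\phi_v^{-T}\phi_H^T$ is the time-$T$ map of $g\circ\phi_v^t$. So $Z_T=\int_0^TX_{g\circ\phi_v^t}\,dt+O(T^2\ep^2)$, and therefore $S_T=T\bar g+O(T^2\ep^2)$. This proves (\ref{goal}).
\end{proof}

For class (B) we need closed orbits with non-zero critical modules, and we find them by minimax.

\begin{proof}[Proof of Proposition \ref{key} for class (B)]
We lift everything to the sphere. For small $\ep$, the Hamiltonian $H$ is dual to a Finsler metric to which Lemma \ref{nearby} and Theorem \ref{parity} apply. Let $c_j^\pm$ be its closed geodesics of lengths $\ell_j^\pm$.

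Write $p\in\Z^{n+2}$ as $(p_*,p_0,\dots,p_n)$, where $p_*$ belongs to the round geodesic flow. For each root of unity among the eigenvalues of $P_{c_j^\pm}$, of order $q$ say, consider the homomorphism $p\mapsto p_*\pm p_j$ modulo $q$. There are at most $B=4n(2n+2)$ of these. By Lemma \ref{nearby}(ii), all the orders $q$ exceed $B!$ when $\ep$ is small. Apply Lemma \ref{approx} to these homomorphisms and put $m_j^\pm=p_*\pm p_j$. Then the iterates
\begin{equation}\label{iterates}
(c_j^\pm)^{m_j^\pm},\qquad0\le j\le n,
\end{equation}
are non-degenerate and of even index, and their lengths are $T+O(T|v-\om|)$.

\medskip
{\bf Step 1.} {\it Two minimax values.}

Take $c_1<1$, and let $\mathcal U$ be the convex set of Hamiltonians $K$ with $T\|K-H_v\|_2<c_0$. For small $c_0$, each $K\in\mathcal U$ is dual to a Finsler metric. Denote its energy by $E_K$ and its sublevel sets by $\Lm_K^t$. Put $T_\pm=T\pm\frac34c_1$ and
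$$W(K)=H_*(\Lm_K^{T_+},\Lm_K^{T_-};\Q).$$
By Lemma \ref{window}(ii), no $K\in\mathcal U$ has a period within $c_1/4$ of $T_\pm$. Define $\tau_+(K)$ and $\tau_-(K)$ as the infima of the $t\in[T_-,T_+]$ for which the map
$$H_*(\Lm_K^t,\Lm_K^{T_-};\Q)\to W(K)$$
is onto, respectively non-zero. We shall see in Step 2 that $W(K)\neq0$.

If $\mu^{-1}K\le K'\le\mu K$, then $\Lm_K^t\subset\Lm_{K'}^{\mu t}$ and $\Lm_{K'}^t\subset\Lm_K^{\mu t}$. For $\mu$ close to $1$ these inclusions identify $W(K)$ with $W(K')$, and likewise for equivariant homology. They also give $\mu^{-1}\tau_\pm(K)\le\tau_\pm(K')\le\mu\tau_\pm(K)$. Subdividing segments in $\mathcal U$, we obtain three facts. The dimension of $H_*^{S^1}(\Lm_K^{T_+},\Lm_K^{T_-};\Q)$ is constant on $\mathcal U$. If $K\le K'$, inclusion induces an isomorphism $W(K)\to W(K')$. Finally,
\begin{equation}\label{lip}
|\tau_\pm(K)-\tau_\pm(K')|\le CT\|K-K'\|_0\qquad\text{for all }K,K'\in\mathcal U .
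\end{equation}

\medskip
{\bf Step 2.} {\it Let $K\in\mathcal U$ and $K\ne H_v$. If $K\le H_v$, then $\tau_+(K)>T$. If $K\ge H_v$, then $\tau_-(K)<T$.}

Write $E_v$ and $\Lm_v^t$ for the energy and the sublevel sets of $H_v$. Let $\rho$ be the retraction of $\Lm_v^{T_+}$ onto a space of broken $H_v$-geodesics. Since $\phi_v^T=\id$, the closed geodesics of length $T$ form a Morse--Bott critical manifold $\mathcal B$ in this space. It is diffeomorphic to the unit tangent bundle of $S^{2n+1}$, so it is connected and simply connected. There is no other critical level between $T_-$ and $T_+$. Hence $W(H_v)$ is $H_*(\mathcal B;\Q)$, shifted by the index of $\mathcal B$. In particular $W(K)\ne0$ for all $K\in\mathcal U$, and $\tau_\pm(K)$ are periods of $K$.

Every tangent direction lies on a geodesic in $\mathcal B$. So in both cases there is $z\in\mathcal B$ with $E_K(z)\ne E_v(z)$.

Suppose $K\ge H_v$, so that $E_K\le E_v$. The descending disc of $E_v$ at $z$ represents a non-zero class in $W(H_v)\cong W(K)$. On this compact disc $E_K<T^2/2$. Thus $\tau_-(K)<T$.

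Suppose $K\le H_v$, so that $E_K\ge E_v$, and assume $\tau_+(K)\le T$. For every $\delta>0$, the top class of $W(H_v)$ then has a representative in $(\Lm_K^{T+\delta},\Lm_K^{T_-})$. This class has non-zero intersection number with the stable manifold of $z$. So there is $\gamma_\delta\in\Lm_K^{T+\delta}$ with $\rho(\gamma_\delta)$ on that stable manifold. It follows that $\rho(\gamma_\delta)\to z$ as $\delta\to0$. A subsequence of the $\gamma_\delta$ converges uniformly, and weakly in $H^1$, to a loop $\gamma$ which agrees with $z$ at the break times. By lower semicontinuity,
$$E_v(\gamma)\le E_K(\gamma)\le T^2/2=E_v(z).$$
The short arcs of $z$ are the unique minimizers of $E_v$ between their end points. Hence $\gamma=z$ and $E_K(z)=E_v(z)$, a contradiction.

\medskip
{\bf Step 3.} {\it If $K=(1+b)H_v\in\mathcal U$ and $b$ is $\phi_v$-invariant, then}
\begin{equation}\label{extreme}
\tau_+(K)=\frac T{1+\min b},\qquad \tau_-(K)=\frac T{1+\max b}.
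\end{equation}

Consider the smooth functions $\varphi:\R\to\R$ with $\varphi'>0$ for which $K_\varphi=(1+\varphi\circ b)H_v$ lies in $\mathcal U$. They form a convex set which contains the identity. By Lemma \ref{window}(iii),
$$\tau_+(K_\varphi)=\frac T{1+\varphi(b_0)}$$
for a critical value $b_0$ of $b$. By (\ref{lip}), $b_0$ varies continuously along segments of functions $\varphi$. By Sard's theorem it is therefore independent of $\varphi$. By continuity the formula remains true when $\varphi'\ge0$.

Suppose $b_0>\min b$. Choose a small non-decreasing $\varphi\le0$ with $\varphi(b_0)=0$ and $\varphi(\min b)<0$. Then $K_\varphi\le H_v$, $K_\varphi\ne H_v$ and $\tau_+(K_\varphi)=T$. This contradicts Step 2. The formula for $\tau_-$ is proved in the same way, using $\varphi\ge0$ with $\varphi(\max b)>0$.

\medskip
{\bf Step 4.} {\it $|\tau_\pm(H)-T|\le CT|v-\om|$.}

The Hamiltonian $H_\om\in\mathcal U$ has exactly $2n+2$ critical circles with length in $(T_-,T_+)$, all non-degenerate and of even index. By Step 1,
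$$\dim H_*^{S^1}(\Lm_H^{T_+},\Lm_H^{T_-};\Q)=2n+2 .$$
Each of the $2n+2$ geodesics (\ref{iterates}) contributes one to the sum (\ref{additive}). So every other critical circle of $H$ in this range has zero critical module. By the Gysin sequence its ordinary rational local homology is zero as well. The ordinary rational homology of the sublevel sets changes at $\tau_\pm(H)$. Hence these two numbers are lengths of geodesics in (\ref{iterates}).

\medskip
{\bf Step 5.} {\it Proof of (\ref{goal}).}

Let $\chi=\frac1T\int_0^Tt\,g\circ\phi_v^t\,dt$. The derivative of $\chi$ along $\phi_v$ is $g-\bar g$, and $\|\chi\|_3\le CT\ep\le1$. By the antisymmetry of the Poisson bracket,
$$H\circ\phi_\chi^s=H_v+g\circ\phi_\chi^s-\int_0^s(g-\bar g)\circ\phi_\chi^{s'}\,ds' .$$
With (\ref{tame}) this gives
$$\|H\circ\phi_\chi^s-H_v\|_2\le C\ep\quad(0\le s\le1),\qquad\|H\circ\phi_\chi^1-H_v-\bar g\|_0\le CT\ep^2 .$$
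So the path $H\circ\phi_\chi^s$ stays in $\mathcal U$. Its members all have the same discrete set of periods. By (\ref{lip}), the values $\tau_\pm$ are constant along the path. Step 4 and (\ref{lip}) now yield
$$|\tau_\pm(H_v+\bar g)-T|\le CT\big(|v-\om|+T\ep^2\big).$$
By (\ref{extreme}) with $b=\bar g/H_v$, this is (\ref{goal}).
\end{proof}

\section{Proofs of Theorems 1.1 and 1.2}

\begin{proof}[Proof of Theorem \ref{main}(i) and Theorem \ref{reeb}]
Let $H=H_\om+f_0$ be of class (A) or (B). We show that if $\|f_0\|_r$ is small, for a suitable $r$, then $H\circ\Psi=H_\om$ for a smooth homogeneous symplectomorphism $\Psi$. Theorem \ref{reeb} follows by writing $\beta=\alpha/H$. Theorem \ref{main}(i) follows by taking $H=F^*$, where $F$ has finitely many closed geodesics.

\medskip
{\bf Step 1.} {\it One step of the iteration.}

Let $\Pi_\lambda$, $\lambda\ge1$, be smoothing operators on $Y$ with
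$$\|\Pi_\lambda f\|_{m+m'}\le C_{m+m'}\lambda^{m'}\|f\|_m,\qquad\|f-\Pi_\lambda f\|_0\le C_m\lambda^{-m}\|f\|_m .$$
Given $H_\om+f$ in our class, put $h=\Pi_\lambda f-\av{\Pi_\lambda f}$ and let $\chi$ solve (\ref{cohom}). With $\varrho=\sigma+1$ we have
\begin{equation}\label{chi}
\|\chi\|_{m+1}\le C_m\lambda^\varrho\|f\|_m .
\end{equation}
Then $(H_\om+f)\circ\phi_\chi^1=H_\om+f^+$ belongs to the same class, and
$$f^+=f\circ\phi_\chi^1-\int_0^1h\circ\phi_\chi^s\,ds .$$
Assume $\|f\|_3\le\min\{\ep_0,1\}$ and $\|\chi\|_2\le1$. By (\ref{tame}) and (\ref{chi}),
\begin{equation}\label{high}
\|f^+\|_m\le C_m\lambda^\varrho\|f\|_m\qquad(m\ge1).
\end{equation}
Also $\|f^+-(f-h)\|_0\le C\|f\|_1\|\chi\|_1$ and $\|f-h\|_0\le\|\av f\|_0+2\|f-\Pi_\lambda f\|_0$. Proposition \ref{key} therefore gives
\begin{equation}\label{low}
\|f^+\|_0\le C\|f\|_3^{1+\kappa}+C_r\lambda^{-r}\|f\|_r+C\lambda^\varrho\|f\|_1^2 .
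\end{equation}

\medskip
{\bf Step 2.} {\it Convergence.}

Put $A=8\varrho/\kappa$ and fix an integer $r\ge3A$, so that $6/r\le\kappa/4$. Let $\lambda_0$ be large and $\lambda_{j+1}=\lambda_j^{1+\kappa/4}$. Suppose $\|f_0\|_r\le\lambda_0^{-A}$. Define $\chi_j$ and $f_{j+1}=f_j^+$ by Step 1 with $\lambda=\lambda_j$. We claim that
\begin{equation}\label{induct}
\|f_j\|_0\le\lambda_j^{-A},\qquad\|f_j\|_r\le\lambda_j^A\qquad\text{for all }j.
\end{equation}
Assume this for some $j$. Interpolation gives $\|f_j\|_3\le C\lambda_j^{-A(1-\kappa/4)}$, so the assumptions of Step 1 hold. Since $\kappa<\frac12$, each term on the right of (\ref{low}) is at most $C\lambda_j^{-A(1+\kappa/2)}$. By (\ref{high}), $\|f_{j+1}\|_r\le C\lambda_j^{A(1+\kappa/8)}$. For large $\lambda_0$ this proves (\ref{induct}) for $j+1$.

For every $m\ge1$, (\ref{high}) gives
$$\lambda_{j+1}^{-A}\|f_{j+1}\|_m\le C_m\lambda_j^{-\varrho}\cdot\lambda_j^{-A}\|f_j\|_m .$$
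So the sequence $\lambda_j^{-A}\|f_j\|_m$ is bounded. Interpolating between the norms of orders $0$ and $4m$, we get $\|f_j\|_m=O(\lambda_j^{-A/2})$. By (\ref{chi}), $\sum_j\|\chi_j\|_{m+1}<\infty$ for every $m$. Hence the maps $\Psi_j=\phi^1_{\chi_0}\circ\dots\circ\phi^1_{\chi_{j-1}}$ and their inverses converge in $C^\infty$. Since $H\circ\Psi_j=H_\om+f_j$, the limit $\Psi$ satisfies $H\circ\Psi=H_\om$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
We use the conjugation method of Anosov and Katok \cite{AK}, \cite{Ka} in its Baire category form. We keep the notation of Section 5, with $Y=\{F_a^*=1\}\subset T^*M$ and $\om=(1,a)$. The estimates (\ref{tame}) do not depend on the arithmetic of $\om$.

Let $\mathcal G$ be the group of homogeneous symplectomorphisms which are the identity near the $2n+2$ closed orbits of $H_\om$. Let $\mathcal A$ be the intersection of the $C^\infty$-closure of $\{H_\om\circ\Psi\mid\Psi\in\mathcal G\}$ with a small open neighborhood of $H_\om$. It is a Baire space consisting of duals of Finsler metrics. Every $K\in\mathcal A$ agrees with $H_\om$ to infinite order along the $2n+2$ orbits. So these remain closed orbits of $K$ with the same periods, and all their iterates are non-degenerate.

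For $L\in\N$, the set of $K\in\mathcal A$ with no other closed orbit of period at most $L$ is open, by non-degeneracy and compactness. It is dense, since it contains the conjugates of $H_\om$. Thus a residual subset of $\mathcal A$ consists of duals of bumpy metrics in $\mathcal F_a$ with exactly $2n+2$ closed geodesics.

Embed $Y$ in a Euclidean space and put $\mathcal N(K)=\sup_t\|\phi_K^t\|_{C^2(Y)}$. This is finite if $K$ is conjugate to $H_\om$, and the sets $\{\mathcal N\le L\}$ are closed. It remains to show that they have empty interior in $\mathcal A$. For this it suffices to find a sequence $\psi\in\mathcal G$ along which
\begin{equation}\label{wild}
H_\om\circ\psi\to H_\om\ \text{ in }C^\infty,\qquad \mathcal N(H_\om\circ\psi)\to\infty .
\end{equation}
Indeed, for fixed $\Psi\in\mathcal G$ we then have $H_\om\circ\psi\circ\Psi\to H_\om\circ\Psi$ and $\mathcal N(H_\om\circ\psi\circ\Psi)\to\infty$.

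A neighborhood of a principal orbit in $Y$ has the form $(\T/\Gamma_0)\times O$, where $\Gamma_0$ is finite and $O$ is a ball. It is disjoint from the closed orbits of $H_\om$. As $\om$ is not Diophantine, there is an unbounded sequence of $l\in\Z^{n+2}$ along which $|l|^m|l\cdot\om|\to0$ for every $m$. After multiplying by $|\Gamma_0|$, we may assume that each $l$ is a character of $\T/\Gamma_0$. Fix a non-zero bump function $\varphi$ on $O$ and put
$$\chi_l(\vartheta,x)=|l|^{-5/2}\varphi(x)\cos(l\cdot\vartheta),\qquad\psi=\phi^1_{\chi_l}\in\mathcal G .$$
Then $\|\chi_l\|_2\to0$. The derivative $h_l$ of $\chi_l$ along $\phi_\om$ satisfies $\|h_l\|_m\le C_m|l|^m|l\cdot\om|$. Since $H_\om\circ\psi-H_\om=-\int_0^1h_l\circ\phi_{\chi_l}^s\,ds$, the first part of (\ref{wild}) follows from (\ref{tame}).

The vector field $X=X_{\chi_l}$ satisfies $\|X\|_m\le C_m|l|^{m-3/2}$. The covector $l\cdot d\vartheta$ almost annihilates the Reeb field, so its restriction to $\ker\alpha$ has norm comparable to $|l|$. Hence $\|X\|_2\ge|l|^{1/2}/C$. In local coordinates,
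$$\|\psi^{-2}-\id+2X\|_2\le C\big(\|X\|_3\|X\|_0+\|X\|_2\|X\|_1\big)\le C .$$
So the $C^2$-norm of $\psi^{-2}$ tends to infinity.

Choose $\vartheta\in\T$ with $l\cdot\vartheta=\pi$. Then $\chi_l\circ\vartheta=-\chi_l$, and so $\psi^{-1}\vartheta\psi=\psi^{-2}\vartheta$. The flow of $H_\om\circ\psi$ is $\psi^{-1}\phi_\om^t\psi$, and $\phi_\om^t$ is dense in $\T$. This proves the second part of (\ref{wild}).
\end{proof}

\end{document}
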